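# Simple closed geodesics in variable negative curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every closed negatively curved manifold of dimension at least three, all but an exponentially small proportion of the closed geodesics are simple. Every complete negatively curved manifold of finite volume and dimension at least three has exponentially many simple closed geodesics, and their tangent vectors are dense. No pinching is assumed. This answers the variable-curvature form of a question of Miller and Reid, recorded by Burns and Matveev.

## 1. Introduction

Throughout, $M$ is a complete connected $C^\infty$ Riemannian manifold of dimension $n\ge3$, with sectional curvature $K<0$ and unit tangent bundle $SM$. We count oriented primitive closed geodesics. A closed geodesic is *simple* if it is embedded.

Miller and Reid asked whether every finite-volume hyperbolic 3-manifold has infinitely many simple closed geodesics. Burns and Matveev [BM, §5.6 of the arXiv version] record this question and pose it "for manifolds of variable negative curvature in any dimension".

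**Previous results.** Adams, Hass and Scott [AHS] found one simple closed geodesic in every orientable finite-volume hyperbolic 3-manifold. Kuhlmann [Ku] and Xia [Xi] found infinitely many in the cusped case. The constant-curvature question was settled in 2026 by two independent papers.

- Luo and Marković [LM] proved that in a closed hyperbolic $n$-manifold, most closed geodesics of length about $L$ have an embedded collar of width $L^{-\kappa}$, for any $\kappa>3/(n-2)$.
- Han and Yang [HY] proved that a finite-volume hyperbolic $n$-manifold has $O(e^{(n-1-\delta_n)L})$ non-simple closed geodesics of length at most $L$, with $\delta_n>0$.

Outside constant curvature, all closed geodesics are simple for generic metrics on closed manifolds [Ra] and for certain arithmetic complex hyperbolic surfaces [DMPV]. To my knowledge, even the existence of infinitely many simple closed geodesics was open for an arbitrary negatively curved metric.

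**New results.** Let $\ell(c)$ be the length of a closed geodesic $c$. Let $w(c)$ be the least distance between two distinct lifts of $c$ to the universal cover. Then $c$ is simple exactly when $w(c)>0$, and it then has an embedded tube of radius $w(c)/2$.

**Theorem A.** *Let $M$ be closed, and let $\varphi:SM\to\mathbb R$ be Hölder continuous with topological pressure $P$. There are $C,\alpha,\eta>0$ such that, for all $L\ge1$ and $\varepsilon\ge0$,*
$$\sum_{\substack{L\le \ell(c)<L+1\\ w(c)\le\varepsilon}} e^{\int_c\varphi}\ \le\ CLe^{PL}\big(\varepsilon^\alpha+e^{-\eta L}\big).$$

For $\varphi=0$ the pressure is the topological entropy $h$. By Margulis [Ma], the number of closed geodesics of length at most $L$ is asymptotic to $e^{hL}/(hL)$. Summing over lengths gives the following.

**Corollary.** *If $M$ is closed, it has $O(e^{(h-\eta')L})$ non-simple closed geodesics of length at most $L$, for some $\eta'>0$. Hence*
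$$\#\{c\text{ simple}:\ell(c)\le L\}\sim \frac{e^{hL}}{hL}.$$
*For $\kappa>2/\alpha$, the proportion of these with $w(c)>L^{-\kappa}$ tends to $1$.*

**Theorem B.** *Suppose that $M$ has finite volume or, more generally, that periodic vectors are dense in $SM$. For every nonempty open $O\subset SM$ there is $\eta>0$ such that, for all large $L$, at least $e^{\eta L}$ simple closed geodesics of length at most $L$ have a tangent vector in $O$.*

Some hypothesis is needed in Theorem B: the quotient of $\mathbb H^3$ by the thrice-punctured sphere group has no simple closed geodesic [AHS]. Our exponents are not explicit, and we do not claim density one in the noncompact case.

**Method.** Parkkonen and Paulin [PP], following Margulis, count common perpendiculars by pushing a convex hypersurface along the geodesic flow. They thicken the target so that each perpendicular carries a known mass, and read off the count from the distribution of the expanding hypersurface.

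Our argument resembles this scheme, with self-intersections viewed as common perpendiculars of length zero. On a small piece of horosphere, the geodesics that cross themselves near two given times lie on a smooth curve (§3). This target must be thickened by an exponentially small amount, so qualitative mixing gives no information.

The substitutes used in constant curvature are Liouville volume [LM] and polynomial equations [HY]. Neither is available for Theorem A. The relevant measure is generally singular, and non-conformal expansion can fold a smooth curve. We show instead that a smooth hypersurface in an expanding horosphere leaves a hole of definite size at a positive proportion of times. The use of high derivatives for this purpose is inspired by Yomdin [Yo] and by Lasota–Yorke inequalities.

The letter $C$ denotes constants that may change from line to line.

## 2. An alternative for smooth functions

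Let $\mathbb D$ be the closed unit ball in $\mathbb R^{n-1}$. Write $|F|_j=\sup_{\mathbb D}\|D^jF\|$ and $\|F\|_{C^r}=\sum_{j\le r}|F|_j$. Let $\mathcal F(\lambda,r,A)$ be the set of smooth maps $f:\mathbb D\to\mathbb D$ with $|f|_1\le\lambda$ and $\|f\|_{C^r}\le A$.

**Lemma 1.** *Given $\lambda\in(0,1)$, $r\ge1$ and $A$, there are $\delta\in(0,1)$ and a norm $N$ equivalent to $\|\cdot\|_{C^r}$ such that, for all smooth $F:\mathbb D\to\mathbb R$ and all $f\in\mathcal F(\lambda,r,A)$:*

1. *$N(F\circ f)\le N(F)$;*
2. *$N(F\circ f)\le2\lambda^rN(F)$, unless $F$ has a **hole**, meaning a ball of radius $\delta$ in $\mathbb D$ on which $|F|\ge\delta N(F)$.*

*Proof.* By the chain rule there is $A'=A'(r,A)$ with
$$|F\circ f|_j\le\lambda^j|F|_j+A'\sum_{1\le i<j}|F|_i\qquad(0\le j\le r).$$
Choose $\tau\in(0,1/2]$ with $2A'\tau\le1-\lambda$, and put $N(F)=\sum_{j\le r}\tau^j|F|_j$. Summing gives
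$$N(F\circ f)\le\lambda^r\tau^r|F|_r+\sum_{j<r}\tau^j|F|_j,$$
which proves the first assertion.

By the interpolation inequality on $\mathbb D$, the last sum is at most $\frac12\lambda^rN(F)+A''|F|_0$ for some constant $A''$. So if $N(F\circ f)>2\lambda^rN(F)$, then $|F|_0\ge\lambda^rN(F)/(2A'')$. Since $F$ is $N(F)/\tau$-Lipschitz, it has a hole near a maximum point of $|F|$, provided $\delta$ is small enough. ∎

**Definition.** A finite measure $\nu$ on $\mathbb D$ is *$(r,C_0,\alpha_0)$-diffuse* if
$$\nu\{|F|\le\varepsilon\}\le C_0\|F\|_{C^r}\,\varepsilon^{\alpha_0}$$
for all $\varepsilon>0$ and all smooth $F$ with $|\nabla F|\ge1$ on $\mathbb D$. A family is *uniformly diffuse* if the same positive constants work for all its members.

## 3. Near self-intersections on a horosphere

Write $M=\Gamma\backslash X$ with $X$ simply connected. For a unit vector $v$, let $\pi v$ be its footpoint and $c_v$ its geodesic, and put $v_t=\dot c_v(t)$. For $v\in SX$, let $v^\pm\in\partial X$ be the endpoints of $c_v$.

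For $\xi\in\partial X$, let $\beta_\xi$ be the Busemann function vanishing at a base point $o$. Its gradient $V_\xi$ points away from $\xi$. We write $\phi_t$ for the flow of $V_\xi$ when $\xi$ is understood. Let $H_v$ be the level set of $\beta_{v^-}$ through $\pi v$.

Fix a compact flow-invariant set $\Lambda\subset SM$, with preimage $\tilde\Lambda\subset SX$. On the 2-neighbourhood of $\pi\tilde\Lambda$ we have $-\kappa_2^2\le K\le-\kappa_1^2$, for some $\kappa_1,\kappa_2>0$. We use three standard facts, for $v\in\tilde\Lambda$.

**(G1)** The field $V_{v^-}$ is smooth, and depends continuously on $v\in\tilde\Lambda$ in $C^\infty_{\rm loc}(X)$. In particular, for each $R$, each of its derivatives is bounded on $B(\pi v,R)$ uniformly in $v$.

**(G2)** If $x\in H_v$, $d(x,\pi v)\le1$, $u\in T_xH_v$ and $t\ge0$, then
$$e^{-\kappa_2t}|u|\le|D\phi_{-t}u|\le e^{-\kappa_1t}|u|.$$

**(G3)** If both points $c_v(\pm T)$ are within distance $1$ of a geodesic line $c'$, then $d(\pi v,c')\le Ce^{-\kappa_1T}$.

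Near $\pi v$, (G1) is the unstable manifold theorem for the hyperbolic set $\Lambda$ [HPS], since $V_{v^-}(H_v)$ is the strong unstable leaf of $v$. For large $T$, the map $\phi_{-T}$ carries $B(\pi v,R)$ uniformly close to $c_v$, and flowing forward again gives the full statement. Facts (G2) and (G3) are Jacobi field comparisons (see [HI]). By convexity of distance, they only involve the curvature within distance $1$ of $c_v$.

### Charts

Choose $\iota\in(0,1]$ with $d(x,\gamma x)\ge2\iota$ for all $x\in\pi\tilde\Lambda$ and $\gamma\in\Gamma\setminus\{1\}$. Put $\lambda=e^{-\kappa_1\iota/8}$. Identify $T_{\pi v}H_v$ isometrically with $\mathbb R^{n-1}$, and set
$$\psi_v(z)=\exp^{H_v}_{\pi v}(\rho z).$$
By (G1), we can fix $\rho\le\iota/10$ so small that the following hold for all $v\in\tilde\Lambda$.

- The map $(z,s)\mapsto\phi_s\psi_v(z)$ gives uniformly smooth coordinates on a neighbourhood of $B(\pi v,7\rho)$. Let $\Pi_v$ denote the $z$-coordinate.
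- We have $\|D\psi_v\|\le\rho/\lambda$ on $\mathbb D$, and $\|D\Pi_v\|\le1/(\lambda\rho)$ on $B(\pi v,7\rho)$.

The map $f_v=\Pi_v\circ\phi_{-1}\circ\psi_{v_1}$ fixes $0$. By (G1) and (G2), for every $r$ there is $A_r$ such that
$$f_v\in\mathcal F(\lambda,r,A_r)\quad\text{for all }v\in\tilde\Lambda. \tag{1}$$

Let $\omega<\rho/2$ be a small constant, fixed in the next proof. For $t\ge\iota/2$ and $0<\varepsilon\le\omega$, define
$$\mathcal R(t,\varepsilon)=\{u\in SM:\ d(c_u(s-t),c_u(s'))\le\varepsilon\text{ for some }|s|,|s'|\le\omega\}.$$
Let $E(v,t,\varepsilon)$ be the set of $z$ with $\rho|z|\le\omega$ for which $V_{v^-}(\psi_vz)$ projects into $\mathcal R(t,\varepsilon)$.

**Proposition 2.** *There is $\omega>0$, depending only on $\Lambda$, with the following property. For every $(r,C_0,\alpha_0)$ there are $C,\alpha>0$ such that*
$$\nu(E(v,t,\varepsilon))\le C\varepsilon^\alpha$$
*for all $(r,C_0,\alpha_0)$-diffuse $\nu$, all $v\in\tilde\Lambda$, all $t\ge\iota/2$ and all $0<\varepsilon\le\omega$.*

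*Proof.* Assume that $E=E(v,t,\varepsilon)$ is nonempty, and put $x_0=\pi v$. In Steps 1–3 the constants do not depend on $v$, $t$ or $\omega$.

*Step 1: $E$ lies near a curve.* If $z\in E$, there are $\gamma\in\Gamma$ and $|s|,|s'|\le\omega$ with
$$d(\gamma\phi_{s-t}\psi_vz,\ \phi_{s'}\psi_vz)\le\varepsilon. \tag{2}$$
Then $d(\gamma\phi_{-t}x_0,x_0)\le5\omega$. Since $10\omega<2\iota$, the element $\gamma$ is the same for all $z\in E$. Define
$$\Phi(z,s)=\Pi_v(\gamma\phi_{s-t}\psi_vz),\qquad z\in\mathbb D,\ |s|\le2\omega.$$
The argument of $\Pi_v$ lies within $\rho+7\omega<7\rho$ of $x_0$. As $t-s\ge3\iota/8$, (G2) gives
$$\|D_z\Phi\|\le\lambda^{-2}e^{-\kappa_1(t-s)}\le\lambda.$$
Also $|\Phi(0,s)|\le7\omega/(\lambda\rho)<1-\lambda$ if $\omega$ is small. So $\Phi(\cdot,s)$ has a unique fixed point $\sigma(s)$, in the interior of $\mathbb D$. Applying $\Pi_v$ to (2) gives $|z-\Phi(z,s)|\le\varepsilon/(\lambda\rho)$. Hence
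$$E\text{ lies within distance }C\varepsilon\text{ of }\sigma([-\omega,\omega]). \tag{3}$$

*Step 2: each derivative of $\sigma$ is bounded.* With $k=\lfloor t\rfloor$,
$$\phi_{-k}\circ\psi_v=\psi_{v_{-k}}\circ(f_{v_{-k}}\circ\cdots\circ f_{v_{-1}}).$$
By (1) and Lemma 1(1), applied to the coordinate functions, the composition in parentheses is bounded in each $C^j$ independently of $k$. The remaining factor of $\Phi$ is $(z,s)\mapsto\Pi_v\gamma\phi_{s+k-t}\psi_{v_{-k}}z$, which is bounded in each $C^j$ by (G1). The implicit function theorem now bounds the derivatives of $\sigma$.

*Step 3: $|\sigma''|\le C|\sigma'|$.* The curve $s\mapsto\gamma\phi_{s-t}\psi_vz$ is a unit speed geodesic. If $u$ is its velocity, then
$$\partial_s\Phi=D\Pi_v(u),\qquad\partial_s^2\Phi=\nabla^2\Pi_v(u,u).$$
The map $\Pi_v$ is constant on the flow lines of $V=V_{v^-}$, which are geodesics. Thus $D\Pi_v(V)=0$ and $\nabla^2\Pi_v(V,V)=0$. Writing $u^\perp$ for the component of $u$ orthogonal to $V$, we obtain
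$$|\partial_s^2\Phi|\le C|u^\perp|\le C|\partial_s\Phi|.$$
Differentiating $\sigma=\Phi(\sigma,s)$ gives $\partial_s\Phi=(\mathrm{Id}-D_z\Phi)\sigma'$ and
$$(\mathrm{Id}-D_z\Phi)\sigma''=D_z^2\Phi(\sigma',\sigma')+2(D_z\partial_s\Phi)\sigma'+\partial_s^2\Phi.$$
The claimed inequality follows.

Put $\theta=|\sigma'(0)|$. By Gronwall's inequality, we can now fix $\omega$ so small that
$$|\sigma'(s)-\sigma'(0)|\le\theta/2\qquad(|s|\le2\omega).$$

*Step 4: the measure of $E$.* Put $\tau=\varepsilon^{\alpha_0/(2r+2\alpha_0)}$, so that $\varepsilon\le\tau\le1$.

If $\theta\le\tau$, then (3) gives $E\subset\{|z_1-\sigma_1(0)|\le C\tau\}$. Hence $\nu(E)\le C\tau^{\alpha_0}$.

If $\theta>\tau$, rotate the coordinates so that $\sigma'(0)=(\theta,0,\dots,0)$. Then $\sigma_1'\ge\tau/2$. Since $n\ge3$, there is a second coordinate $\sigma_2$. Fix a smooth cutoff $\chi$, equal to $1$ on $[-\omega,\omega]$ and supported in $(-2\omega,2\omega)$. Extend $G=(\chi\sigma_2)\circ\sigma_1^{-1}$ by zero to $\mathbb R$, and put $F(z)=z_2-G(z_1)$. Then
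$$1\le|\nabla F|\le C/\tau,\qquad\|F\|_{C^r}\le C\tau^{-2r},$$
and $F$ vanishes on $\sigma([-\omega,\omega])$. By (3), $|F|\le C\varepsilon/\tau$ on $E$. Therefore
$$\nu(E)\le C\tau^{-2r}(\varepsilon/\tau)^{\alpha_0}=C\tau^{\alpha_0}.\qquad∎$$

## 4. Proof of Theorem A

Let $M$ be closed. Rescale so that $K\le-1$, and take $\Lambda=SM$ and $\kappa_1=1$. Let $m$ be the equilibrium state of $\varphi$. We use the following properties [PPS, Chapters 3 and 6].

**(E1)** In the coordinates $(\xi,\zeta,s)=(u^-,u^+,\beta_{u^-}(\pi u))$, the lift of $m$ has a locally bounded density with respect to $d\mu^-(\xi)\,d\mu^+(\zeta)\,ds$. Here $\mu^\pm$ are probability measures on $\partial X$.

**(E2)** The measure $\mu^+$ has full support and is doubling for the visual metric $d_o$.

**(E3)** For every $\delta_0>0$ there is $C$ such that, for all $v\in SM$ and $T\ge0$,
$$m\{u:\ d(c_u(s),c_v(s))<\delta_0\text{ for }0\le s\le T\}\ge C^{-1}e^{\int_0^T\varphi(v_s)\,ds-PT}.$$

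The next lemma is a form of the known estimate for mean porous sets [KR, Bu]. We include a proof.

**Lemma 3.** *Let $\mu$ be a doubling probability measure of full support on a compact metric space, and let $b\ge1$. Let $Z$ be a closed set. Suppose that for each $x\in Z$ there are at least $p$ integers $k\ge0$ for which some point $y$ satisfies*
$$d(x,y)\le be^{-k},\qquad d(y,Z)\ge e^{-k}/b.$$
*Then $\mu(Z)\le Ce^{-p/C}$, where $C$ depends only on $b$ and the doubling constant.*

*Proof.* Assume $\mu(Z)>0$. Put $r_k=2be^{-k}$ and
$$S_k=\{y:\ e^{-k}/(2b)\le d(y,Z)\le r_k\}.$$
The sets $S_k$ have bounded overlap. For $x,k,y$ as in the statement, the ball $B(y,e^{-k}/(2b))$ lies in $S_k\cap B(x,r_k)$. By doubling and Fubini,
$$p\,\mu(Z)\le C\sum_k\int_Z\frac{\mu(S_k\cap B(x,r_k))}{\mu(B(x,r_k))}\,d\mu(x)\le C\sum_k\int_{S_k}\frac{\mu(Z\cap B(y,r_k))}{\mu(B(y,r_k))}\,d\mu(y).$$
The right side is at most $C\int\mathcal M1_Z\,d\mu$, where $\mathcal M$ is the Hardy–Littlewood maximal operator. By the weak $(1,1)$ inequality, this is at most
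$$C\int_0^1\min\{1,C\mu(Z)/s\}\,ds\le C\mu(Z)\Big(1+\log\frac1{\mu(Z)}\Big).$$
Divide by $\mu(Z)$. ∎

Fix a compact set $\mathcal K\subset SX$ that projects onto $SM$. For $v\in\mathcal K$ and $x\in H_v$, write $x^+=V_{v^-}(x)^+$. Let $\nu_v$ be the pullback of $\mu^+$ to $\frac12\mathbb D$ under the injective map $z\mapsto(\psi_vz)^+$.

**Proposition 4.** *The measures $\nu_v$, $v\in\mathcal K$, are uniformly diffuse.*

*Proof.* Choose $r$ with $2\lambda^r\le e^{-2\kappa_2}$. Take $N$ and $\delta$ from Lemma 1 for $(\lambda,r,A_r)$. Let $|\nabla F|\ge1$ and put
$$Z=\psi_v\big(\{z\in\tfrac12\mathbb D:\ |F(z)|\le\varepsilon\}\big).$$
We may assume that $\varepsilon$ is small.

Fix $x\in Z$ and let $u=V_{v^-}(x)$. For $k\ge1$, the set $\phi_{-k}\psi_{u_k}(\mathbb D)$ lies in $\psi_v(\mathbb D)$ by (G2). So we may define
$$F_k=F\circ\Pi_v\circ\phi_{-k}\circ\psi_{u_k}.$$
Then $F_{k+1}=F_k\circ f_{u_k}$ and $N(F_1)\le C\|F\|_{C^r}$. Applying (G2) to $\nabla F_k(0)$ gives
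$$N(F_k)\ge C_1^{-1}e^{-\kappa_2k}. \tag{4}$$

Let $k_*$ be the largest integer with $\delta C_1^{-1}e^{-\kappa_2k_*}>\varepsilon$. If $q$ of the functions $F_1,\dots,F_{k_*}$ have no hole, Lemma 1 and (4) give
$$e^{-\kappa_2k_*}\le C\|F\|_{C^r}\,e^{-2\kappa_2q}.$$
Consequently the number of $k\le k_*$ for which $F_k$ has a hole is at least
$$\frac1{2\kappa_2}\log\frac1{\varepsilon\|F\|_{C^r}}-C. \tag{5}$$

For such a $k$, let $y\in H_v$ be the image of the centre of the hole under $\phi_{-k}\psi_{u_k}$. On the hole, $|F_k|>\varepsilon$. Writing $d^H$ for intrinsic distance in horospheres, we get
$$d^H(\phi_kx,\phi_ky)\le\rho,\qquad d^H(\phi_ky,\phi_kZ)\ge\lambda\rho\delta. \tag{6}$$

For distinct $y,y'\in\psi_v(\mathbb D)$, let $T(y,y')$ be the time at which $d^H(\phi_Ty,\phi_Ty')=1$. Up to a bounded error, this is the time at which the two rays separate, and hence the Gromov product of their endpoints. Thus $d_o(y^+,y'^+)\asymp e^{-T(y,y')}$, uniformly for $v\in\mathcal K$.

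By (G2) and (6), $T(x,y)\ge k$, while $T(y,x')\le k+\log(1/(\lambda\rho\delta))$ for every $x'\in Z$. So Lemma 3 applies to $Z^+=\{x^+:x\in Z\}$, with a uniform $b$ and with $p$ given by (5). It yields
$$\mu^+(Z^+)\le C(\varepsilon\|F\|_{C^r})^{\alpha_0}$$
for some $\alpha_0\in(0,1]$. Since $\|F\|_{C^r}\ge1$, this proves the proposition. ∎

For fixed $(\xi,s)$, the footpoints of the vectors of $\mathcal K$ with these coordinates lie on one horosphere. They are covered by boundedly many horospherical balls of radius $\omega$ centred at such footpoints. Hence (E1) and Propositions 2 and 4 give
$$m(\mathcal R(t,\varepsilon))\le C\varepsilon^\alpha\qquad(t\ge\iota/2,\ 0<\varepsilon\le\omega). \tag{7}$$

We pass to closed geodesics by packing Bowen balls, as Luo and Marković do for Liouville measure [LM]. Put $\delta_0=\omega/4$. It suffices to treat lengths in $[L,L+\delta_0]$ with $L$ large. Choose a parametrization of each such closed geodesic $c$, and put
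$$U_c=\{u:\ d(c_u(s),c(s))<\delta_0\text{ for }-3L/4\le s\le L/4\}.$$
By (E3), $m(U_c)\ge C^{-1}e^{\int_c\varphi-PL}$.

The sets $U_c$ are disjoint. Indeed, if $U_c$ meets $U_{c'}$, then suitable lifts $\tilde c,\tilde c'$ stay $2\delta_0$-close on this time interval. The deck transformations translating them by one period send $\tilde c(-3L/4)$ to points at distance at most $6\delta_0<2\iota$. These transformations are therefore equal, and $c=c'$.

Thus $\sum_c e^{\int_c\varphi}\le Ce^{PL}$, which settles the case $\varepsilon>\omega/2$.

Now suppose that $w(c)\le\varepsilon\le\omega/2$. There are $\gamma\ne1$ and $s,s'$ with
$$d(\tilde c(s),\gamma\tilde c(s'))\le\varepsilon,\qquad|s-s'|\le\ell(c)/2.$$
Then $|s-s'|\ge2\iota-\varepsilon\ge\iota$. So we may choose the parametrization such that $d(c(-t),c(0))\le\varepsilon$ for some $t\in[\iota,\ell(c)/2]$.

By (G3), for $u\in U_c$ the geodesic $c_u$ passes within $Ce^{-L/4}$ of both $c(-t)$ and $c(0)$. It does so at times within $\omega/2$ of $-t$ and $0$. Hence
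$$U_c\subset\mathcal R(t',\varepsilon+Ce^{-L/4}),$$
where $t'$ is a point of $\omega\mathbb Z$ nearest to $t$. There are $O(L)$ possible values of $t'$. By disjointness and (7),
$$\sum_{\substack{L\le\ell(c)\le L+\delta_0\\ w(c)\le\varepsilon}}e^{\int_c\varphi}\le CLe^{PL}(\varepsilon+e^{-L/4})^\alpha.$$
This proves Theorem A. ∎

## 5. Proof of Theorem B

We now have no control of the geometry at infinity. We construct a compact invariant set that carries diffuse measures, and choose a random closed geodesic in it.

No geodesic of $X$ bounds a flat strip, so the following hold [Ba, §III.3].

**(B1)** The endpoint map identifies the space of oriented geodesic lines with an open subset of $\partial X\times\partial X$.

**(B2)** If $g\in\Gamma$ translates a geodesic from $g^-$ to $g^+$ (we call $g$ *axial*), then $g^k\to g^+$ uniformly on compact subsets of $\partial X\setminus\{g^-\}$.

**(B3)** If $M$ has finite volume, periodic vectors are dense in $SM$.

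So we assume only that periodic vectors are dense.

### 5.1. A cross-section

Choose $v^*\in SX$ projecting to a periodic vector in $O$, and let $a\in\Gamma$ translate $c_{v^*}$ forwards. Take $o=\pi v^*$. Let $\psi:\mathbb D\to\Sigma\subset H_{v^*}$ be the chart of §3 for this single closed orbit. Thus $\Sigma$ lies within distance $1/10$ of $o$. Put $e_\xi(z)=V_\xi(\psi z)^+$.

Using (B1), choose compact neighbourhoods $U^\pm$ of $a^\pm$ with three properties.

- For $\xi\in U^-$, we have $\langle V_\xi,V_{a^-}\rangle>0$ on $B(o,1)$. Each flow line of $V_\xi$ then meets $\Sigma$ at most once, and transversally. In particular $e_\xi$ is injective.
- Each pair in $U^-\times U^+$ is joined by a geodesic crossing the interior of $\Sigma$, with tangent vector there projecting into $O$.
- The compact set $W=\bigcup_{\xi\in U^-}e_\xi(\mathbb D)$, which contains $U^+$, is disjoint from $U^-$.

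Call $g\in\Gamma$ *admissible* if
$$gW\subset\operatorname{int}U^+,\qquad g^{-1}U^-\subset U^-,\qquad\beta_\xi(gy)\ge\beta_\xi(x)+1\quad(\xi\in U^-,\ x,y\in\Sigma).$$
Products of admissible elements are admissible.

If $g$ is axial and $g^\pm\in\operatorname{int}U^\pm$, then all high powers of $g$ are admissible. The two inclusions follow from (B2). The inequality holds because $g^k\Sigma$ goes to infinity within uniformly bounded distance of the ray from $\Sigma$ to $g^+$ on the geodesic $(\xi,g^+)$.

For admissible $g$ and $\xi\in U^-$, define
$$f_{g,\xi}=e_\xi^{-1}\circ g\circ e_{g^{-1}\xi}:\mathbb D\to\mathbb D.$$
This map slides $g\Sigma$ back to $\Sigma$ along $V_\xi$. It satisfies
$$f_{gg',\xi}=f_{g,\xi}\circ f_{g',g^{-1}\xi}.$$

Replace $a$ by a power so that it is admissible and $|f_{a,a^-}|_1<1/2$; this is possible by (G2). Choose in order:

- $\lambda_0\in(0,1)$, strictly smaller than all singular values of $Df_{a,a^-}$ on $\mathbb D$;
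- $r$ with $2^{1-r}\le\lambda_0^2$, and $A>\|f_{a,a^-}\|_{C^r}$;
- $N$ and $\delta$ from Lemma 1 for $(1/2,r,A)$.

These choices precede the choice of the other generators, whose geometry we cannot control.

### 5.2. The compact invariant set

Choose open balls $D_1,\dots,D_p\subset\mathbb D$, with $p\ge2$ and distinct centres, such that every ball of radius $\delta$ in $\mathbb D$ contains one of them. By (B1) and transversality, there are a neighbourhood $U'\subset U^-$ of $a^-$ and disjoint nonempty open sets $O_i\subset\partial X$ with
$$O_i\subset e_\xi(D_i)\quad\text{for all }\xi\in U'.$$

By density of periodic vectors, there are axial $b_i\in\Gamma$ with $b_i^-\in\operatorname{int}U^-$ and $b_i^+\in aO_i$. After passing to powers, each $b_i$ is admissible and $b_iW\subset aO_i$. Then $a^jb_iW\subset a^{j+1}O_i$, so
$$f_{a^jb_i,\xi}(\mathbb D)\subset f_{a^{j+1},\xi}(D_i)\quad\text{whenever }a^{-j-1}\xi\in U'. \tag{8}$$

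Let $(g_k)_{k\in\mathbb Z}$ be a sequence in a fixed finite set of admissible elements. Define $\gamma_0=1$ and $\gamma_k=\gamma_{k-1}g_k$. By nestedness, there are points
$$\xi\in\bigcap_k\gamma_kU^-,\qquad\zeta\in\bigcap_k\gamma_kU^+.$$
The geodesic $(\xi,\zeta)$ crosses each $\gamma_k\Sigma$, at times $t_k$ satisfying $1\le t_{k+1}-t_k\le C$.

Any two such geodesics stay at bounded distance, and so coincide. Both intersections are therefore single points. The point $\xi$ depends only on $(g_k)_{k\le0}$, the point $\zeta$ depends only on $(g_k)_{k\ge1}$, and both depend continuously on the sequence.

Apply this to all sequences in $\{a,b_1,\dots,b_p\}$. The resulting geodesics project to a compact invariant set $\Lambda\subset SM$. From now on, the notation $\iota,\rho,\omega,\kappa_1,\psi_v$ of §3 refers to this $\Lambda$.

The backward endpoints $\xi$ form a compact set $\Xi\ni a^-$, and $g^{-1}\Xi\subset\Xi$ for every positive word $g$ in these generators. By (G1), $f_{g,\xi}$ is a smooth embedding that depends continuously on $\xi\in\Xi$ in the $C^\infty$ topology.

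By (B2), there is then $J\ge1$ such that, for all $j\ge J$ and $\xi\in\Xi$:

- $a^{-j}\xi\in U'$;
- $f_{a,a^{-j}\xi}$ belongs to $\mathcal F(1/2,r,A)$, and all singular values of its derivative are at least $\lambda_0$.

### 5.3. Diffuse measures

For an integer $q$, call the words $a^jb_i$ with $J\le j<J+q$ and $1\le i\le p$ *letters*. Choose letters $g_k$ independently and uniformly. For $\xi\in\Xi$, let $\nu_\xi$ be the law of $e_\xi^{-1}(\zeta)$, where $\zeta$ is determined by $g_1,g_2,\dots$.

**Proposition 5.** *If $q$ is large enough, the measures $\nu_\xi$, $\xi\in\Xi$, are uniformly diffuse.*

*Proof.* We prove a drift inequality in the style of Eskin and Margulis [EM]. For $F$ without critical points, put
$$I(F)=\min_{\mathbb D}|\nabla F|,\qquad Q(F)=N(F)/I(F).$$
The ratio $Q$ is bounded below by a positive constant.

Fix $\xi\in\Xi$. Write $F_j=F\circ f_{a^j,\xi}$ and, for $g=a^jb_i$, write $F_g=F\circ f_{g,\xi}$. By Lemma 1(1), the choice of $J$ and compactness of $\Xi$, there is $C_1$ independent of $q,j,\xi,F$ such that
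$$\begin{aligned}N(F_j)&\le C_1N(F),& I(F_j)&\ge C_1^{-1}\lambda_0^jI(F),\\ N(F_g)&\le C_1N(F_j),& I(F_g)&\ge C_1^{-1}I(F_j).\end{aligned} \tag{9}$$

*Case 1: none of $F_{J+1},\dots,F_{J+q}$ has a hole.* Lemma 1(2) gives $N(F_j)\le C\lambda_0^{2j}N(F)$ for $J\le j<J+q$, with $C$ independent of $q$. By (9), $Q(F_g)\le C\lambda_0^jQ(F)$. Averaging over the letter $g$,
$$\mathbb E\,Q(F_g)\le\frac{C}{q(1-\lambda_0)}\,Q(F).$$
Fix $q$ so that the coefficient is at most $1/2$. By Jensen's inequality, $\mathbb E\,Q(F_g)^\theta\le2^{-\theta}Q(F)^\theta$ for all $\theta\in(0,1]$.

*Case 2: some $F_{j+1}$, with $J\le j<J+q$, has a hole.* The hole contains some $D_i$. By (8) and (9), the letter $g=a^jb_i$ satisfies
$$\min_{\mathbb D}|F_g|\ge\delta N(F_{j+1})\ge\delta_1I(F),$$
for a constant $\delta_1=\delta_1(q)>0$.

Call any letter with $\min|F_g|\ge\delta_1I(F)$ an *exit* for $(F,\xi)$. In Case 2, an exit has probability at least $1/(pq)$. By (9), every letter satisfies $Q(F_g)\le C_2Q(F)$, with $C_2=C_2(q)$. Fix $\theta\in(0,1]$ so small that $(1-1/(pq))C_2^\theta<1$.

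Combining the two cases, there is $\lambda_1<1$ such that, for all $F$ and $\xi$,
$$\mathbb E\big[\mathbf 1_{\{g\text{ is not an exit}\}}\,Q(F_g)^\theta\big]\le\lambda_1Q(F)^\theta. \tag{10}$$

Now let $I(F)\ge1$, and apply (10) successively to the pairs $(F\circ f_{\gamma_l,\xi},\gamma_l^{-1}\xi)$, starting with $(F,\xi)$. The probability of no exit in the first $k$ steps is at most
$$C\lambda_1^kQ(F)^\theta\le C\lambda_1^k\|F\|_{C^r}.$$
By (9), $I(F\circ f_{\gamma_l,\xi})\ge\lambda_2^l$ for some $\lambda_2\in(0,1)$. The point $z=e_\xi^{-1}(\zeta)$ lies in every $f_{\gamma_l,\xi}(\mathbb D)$. So an exit in the first $k$ steps forces $|F(z)|\ge\delta_1\lambda_2^k$. Therefore
$$\nu_\xi\{|F|<\delta_1\lambda_2^k\}\le C\lambda_1^k\|F\|_{C^r}\qquad(k\ge0).$$
This is uniform diffuseness, with $\alpha_0=\log\lambda_1/\log\lambda_2$. ∎

### 5.4. Near self-intersections of the random geodesic

Let $c$ be the projection to $M$ of the geodesic of a bi-infinite sequence of independent letters. For $i\le j$, let $\mathcal E(i,j,\varepsilon)$ be the event that
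$$d(c(s),c(s'))\le\varepsilon\quad\text{for some }s\in[t_i,t_{i+1}],\ s'\in[t_j,t_{j+1}]\text{ with }s'-s\ge\iota.$$

**Lemma 6.** *There are $C,\alpha>0$ with $\mathbb P(\mathcal E(i,j,\varepsilon))\le C\varepsilon^\alpha$ for all $i\le j$ and $0<\varepsilon\le\omega$.*

*Proof.* By stationarity, assume $j+1=-k_0$, where $k_0$ is a large constant chosen below. Condition on $(g_k)_{k\le0}$, which fixes $\xi$.

Let $c^z$ be the geodesic from $\xi$ through $\psi z$, parametrized by $\beta_\xi$. The random geodesic is $c^z$ with $z$ distributed according to $\nu_\xi$.

For $k\le0$, the time $t_k$ is within $1$ of the fixed number $\beta_\xi(\gamma_ko)$. Round $s$ and $s'$ to $\omega\mathbb Z$. This covers our event by boundedly many events of the form
$$\dot c^z(T)\text{ projects into }\mathcal R(t,\varepsilon), \tag{11}$$
where $t\ge\iota/2$ and $T\in[-Ck_0,\,2-k_0]$ are determined by the conditioning.

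Let $v\in\tilde\Lambda$ be the tangent vector at time $T$ to the geodesic $(\xi,a^+)$. By (G1) and (G2), the set $\{c^z(T):z\in\mathbb D\}$ has horospherical diameter at most $Ce^{\kappa_1T}$, and it contains $\pi v$. Fix $k_0$ so large that this bound is at most $\omega$. Then
$$c^z(T)=\psi_v(\Theta z),\qquad\rho|\Theta z|\le\omega,$$
for a smooth embedding $\Theta:\mathbb D\to\mathbb D$.

Since $T$ is bounded and $\Xi$ is compact, $\|\Theta\|_{C^r}$ and $\|(D\Theta)^{-1}\|$ are uniformly bounded. So the measures $\Theta_*\nu_\xi$ are uniformly diffuse, by Proposition 5. Event (11) says that $\Theta z\in E(v,t,\varepsilon)$. Apply Proposition 2. ∎

### 5.5. Closing up

Choose $k$ independent letters and repeat them periodically. By uniqueness, the corresponding geodesic is invariant under $\gamma_k$. It projects to a periodic geodesic
$$c:\mathbb R/\ell\mathbb Z\to M,\qquad\ell=t_k-t_0\le Ck,$$
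with a tangent vector in $O$.

Suppose that $c$ is not injective. Then there are $0\le i<k$ and $i\le j\le i+k/2$, and times $s<s'$ in $[t_i,t_{i+1}]$ and $[t_j,t_{j+1}]$ respectively, with $c(s)=c(s')$. This is a geodesic loop, so $s'-s\ge2\iota$.

Fix $(i,j)$. Keep the $k$ consecutive letters that follow the index $i-\lfloor k/4\rfloor$, and resample all other letters independently. The result is a sequence of independent uniform letters.

Shift indices so that the retained letters are $g_1,\dots,g_k$. The old and new geodesics both cross $\Sigma,\gamma_1\Sigma,\dots,\gamma_k\Sigma$. The times $s,s'$ are at least $k/4-2$ from both ends of this stretch. By convexity and (G3), the new geodesic passes within $Ce^{-\kappa_1k/4}$ of both $\tilde c(s)$ and $\tilde c(s')$.

For large $k$, the new sequence therefore lies in one of boundedly many events $\mathcal E(i',j',Ce^{-\kappa_1k/4})$, whose indices depend only on $i,j,k$. Summing Lemma 6 over $(i,j)$ gives
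$$\mathbb P(c\text{ is not injective})\le Ck^2e^{-\alpha\kappa_1k/4}.$$
So for large $k$, the geodesic $c$ is simple with probability at least $1/2$.

It remains to bound the probability of each outcome. The letters $a^Jb_1$ and $a^Jb_2$ map $U^+$ into disjoint sets. Thus, for a given $\zeta_0\in\partial X$, the condition $\zeta_0\in\gamma_kU^+$ excludes at least one letter at each step. It has probability at most $(1-1/(pq))^k$.

A closed geodesic of length at most $Ck$ has $O(k)$ lifts meeting $\Sigma$. It therefore occurs with probability at most $Ck(1-1/(pq))^k$. Hence at least
$$\frac1{2Ck}\Big(1-\frac1{pq}\Big)^{-k}$$
distinct simple closed geodesics of length at most $Ck$ have a tangent vector in $O$. This proves Theorem B. ∎
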